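\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\title{Equiangular lines in subexponential dimension\\ and the multiplicity of the second eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\norm}[1]{\lVert #1\rVert}
\newcommand*{\eqdef}{\stackrel{\text{\tiny{def}}}{=}}
\newcommand*{\veps}{\varepsilon}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\E}{\mathcal{E}}

\begin{document}

\maketitle

\begin{abstract}
We prove that the second eigenvalue of a connected graph with $n$ vertices and maximum degree $\Delta$
has multiplicity $O\bigl(n(\log\Delta/\log n)^3\bigr)$, uniformly over all edge weights.
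As a consequence, the maximum number of lines in $\R^d$ with common angle $\arccos\frac{1}{2k-1}$ equals
$\lfloor k(d-1)/(k-1)\rfloor$ as soon as $d\geq\exp(Ck^{1/3}\log k)$.

The inequality behind these results also shows that the return probabilities on every nonamenable
transitive graph are $O(\rho^nn^{-3/2})$, where $\rho$ is the spectral radius.
\end{abstract}

\section{Introduction}
\paragraph{Background}
Write $N_\alpha(d)$ for the largest number of unit vectors in $\R^d$ with all pairwise inner products
in $\{-\alpha,\alpha\}$. Such vectors span \emph{equiangular lines}. Join two of the vectors by an edge when their
inner product is negative, and let $A$ be the adjacency matrix of the resulting graph. The Gram matrix is then
\begin{equation}\label{eq:gram}
  2\alpha\bigl(\lambda I-A+\tfrac12J\bigr),\qquad\text{where }\lambda\eqdef\frac{1-\alpha}{2\alpha}
\end{equation}
and $J$ is the all-ones matrix. So $A$ has at most one eigenvalue above $\lambda$, and the number of
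lines can exceed $d+1$ only by the multiplicity of~$\lambda$.

The study of $N_\alpha(d)$ goes back to Lemmens and Seidel \cite{ls}. Bukh \cite{bukh} proved that it
is linear in $d$ for each fixed $\alpha$, with slope $2^{O(1/\alpha^2)}$, and conjectured that the true slope for
$\alpha=1/(2k-1)$ is $k/(k-1)$. After progress in \cite{bdks,jp}, Jiang, Tidor, Yao, Zhang and Zhao \cite{jtyzz}
found the slope for every~$\alpha$. Following \cite{jp}, let $k(\lambda)$ be the least order of a graph with spectral radius $\lambda$,
and let $k(\lambda)=\infty$ if there is no such graph. For instance, $k(\lambda)=k$ when $\alpha=1/(2k-1)$. They proved that
\begin{align*}
  N_\alpha(d)&=\lfloor k(d-1)/(k-1)\rfloor&&\text{if }k=k(\lambda)<\infty\text{ and }d>2^{2^{C\lambda k}},\\
  N_\alpha(d)&=d+O_\alpha(d/\log\log d)&&\text{if }k(\lambda)=\infty.
\end{align*}
They then asked how large $d$ really has to be, and how large the multiplicity of the second eigenvalue
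of a connected graph of bounded degree can be. The second question controls the first.

\paragraph{Previously known bounds}
For a connected $n$-vertex graph of bounded degree, the multiplicity is $O(n/\log\log n)$ \cite{jtyzz}.
McKenzie, Rasmussen and Srivastava \cite{mrs} improved this to $n/(\log n)^{1/5-o(1)}$ for regular graphs.
Haiman, Schildkraut, Zhang and Zhao \cite{hszz} constructed graphs with multiplicity of order $\sqrt{n/\log n}$.
They also showed that $n/\log\log n$ is sharp if one counts all eigenvalues within $O(1/\log n)$ of the second.
A better general bound must therefore distinguish equal eigenvalues from nearly equal ones.

Balla \cite{balla} obtained bounds on $N_\alpha(d)$ that are uniform in~$\alpha$. Balla and Buci\'c \cite{bb} showed that
$N_\alpha(d)=(1+o(1))d$ when $\alpha\to0$ and $d$ is superpolynomial in $1/\alpha$. They also proved the exact formula for
$\alpha=1/(2k-1)$ when $d$ is exponential in a power of~$k$.

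\paragraph{New bounds}
We show that the exact formula sets in at a dimension that is subexponential in~$k$.

\begin{theorem}\label{thm:lines}
There is an absolute constant $C$ with the following property. Let $0<\alpha<1$, and put $k=k(\lambda)$.
\begin{enumerate}
\item If $k<\infty$ and $d\geq(2/\alpha)^{Ck^{1/3}}$, then $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$.
\item For all $d\geq(2/\alpha)^C$,
\[
  N_\alpha(d)\leq\max\left\{\left\lfloor\frac{k(d-1)}{k-1}\right\rfloor,\ d+Cd\left(\frac{\log(2/\alpha)}{\log d}\right)^3\right\},
\]
where the first term is omitted if $k=\infty$.
\end{enumerate}
\end{theorem}

This is deduced from our main result, which allows arbitrary weights on the edges and on the vertices.

\begin{theorem}\label{thm:mult}
Let $\Gamma$ be a connected graph on $n\geq2$ vertices with degrees at most $\Delta$, where $\Delta\geq2$. Let $M$ be a symmetric
matrix whose off-diagonal entries are negative on the edges of $\Gamma$ and zero elsewhere. If $M$ has at most one
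negative eigenvalue, then
\[
  \dim\ker M\leq Cn\left(\frac{\log\Delta}{\log n}\right)^3
\]
for an absolute constant $C$.
\end{theorem}

Taking $M=\lambda_2I-A$ shows that the second adjacency eigenvalue of a connected graph of bounded degree has multiplicity
$O(n/\log^3n)$. The same holds for the first positive eigenvalue of any weighted Laplacian.

We do not determine the true order of the multiplicity, but the exponent $3$ is a natural barrier.
The incidence graph of a generalized $g$-gon of order $q\geq2$ has $g=\Theta(\log n/\log\Delta)$, and its second eigenvalue has
multiplicity $\Theta(n/g^3)$ \cite[Section~6.5]{bcn}. Feit and Higman \cite{fh} ruled out large $g$ by an integrality argument.
Replacing $C$ in Theorem~\ref{thm:mult} by a quantity that tends to zero with $\log\Delta/\log n$ would rule out large $g$ again.

The exponent comes from an inequality for Green functions, Lemma~\ref{lem:tripod}, which has a second application.
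Let $p_n$ be the probability that simple random walk on a graph is back at its starting point after $n$ steps,
and let $\rho=\limsup p_n^{1/n}$.

\begin{theorem}\label{thm:walk}
On every connected, locally finite, vertex-transitive graph with $\rho<1$ we have $p_n=O(\rho^nn^{-3/2})$.
\end{theorem}

Regular trees show that this is sharp. That the bound holds on all transient transitive graphs is a folklore conjecture,
recorded by Tang \cite{tang}, who proved it for a class of nonunimodular graphs. The case $\rho=1$ follows from the
work of Varopoulos (see \cite{woess}), so Theorem~\ref{thm:walk} completes the proof of the conjecture.
For hyperbolic groups, precise asymptotics are due to Gou\"ezel and Lalley \cite{gl} and to Gou\"ezel \cite{gouezel}.

Section~\ref{sec:mult} contains the proof of Theorem~\ref{thm:mult}. The other two theorems are derived in
Section~\ref{sec:apps}, and Section~\ref{sec:open} lists some questions.

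\section{Proof of Theorem~\protect\ref{thm:mult}}\label{sec:mult}
\paragraph{Proof sketch}
As in \cite{jtyzz}, we first delete a few vertices so that all principal submatrices of order at most $s=\sqrt n$
are positive definite. On each set of that size, $M+I$ has a nonnegative inverse, its Green function.

Fix a small number $z$. We rescale the rows and columns of $M$ so that, at every vertex, the largest Green function of a small set
has squared norm exactly~$z$. Rescaling preserves the nullity but moves the other eigenvalues, and this is how the
obstacle from \cite{hszz} is avoided. If the boundary of the small set could be ignored, every $f\in\ker M$ would satisfy
$f_o=\langle G(o,\cdot),f\rangle$ at every vertex~$o$. Then $f_o^2\leq z\norm{f}^2$, and the nullity would be at most $zn$.

To deal with the boundary, we cut off both $f$ and $G(o,\cdot)$ along the level sets of a function that has room to vary by about $\log s$.
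The cost of doing so is $1/\log^2s$ times the energy of that function. We bound this energy by $O(z^{-2/3}\log^2\Delta)$,
and so we may take $z$ of order $(\log\Delta/\log s)^3$.

The energy bound is modelled on a property of trees: the three paths that join three points in pairs have exactly one
common vertex. In \cite{gl,gouezel} this picture is carried over to hyperbolic groups, where it compares the second derivative of the
Green function with the cube of the first. We need only one side of that comparison, and we obtain it without any geometry.
Our tool is the geometric mean of two supersolutions, a known source of Hardy inequalities \cite{dfp,kpp}.

\paragraph{Proof details}
We write $M_U$ for the principal submatrix of $M$ on a set $U$, and $\norm{\cdot}$ for the Euclidean norm. Logarithms are natural,
and a sum over $xy$ counts each edge once. We use the standard facts that a positive definite matrix with nonpositive
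off-diagonal entries has a nonnegative inverse, that the inverse is positive if the graph of the matrix is connected,
and that the inverse of a principal submatrix is entrywise at most the inverse of the whole matrix.

In the first three lemmas, $W$ is the vertex set of a finite connected graph, and $L\succeq I$ is a symmetric matrix with
$L_{xy}=-B_{xy}<0$ on the edges and with zeros at all other off-diagonal positions. Put
\[
  G\eqdef L^{-1},\qquad \E(f)\eqdef\langle f,Lf\rangle,\qquad h_x\eqdef\norm{G(x,\cdot)},\qquad r_x\eqdef h_x^2/G_{xx}.
\]
Then $\norm{f}^2\leq\E(f)$, and $G^2\preceq G\preceq I$ gives
\begin{equation}\label{eq:hG}
  h_x^2\leq G_{xx}\leq1.
\end{equation}
A \emph{supersolution} is a nonzero vector $v$ with $Lv\geq0$. It is positive, because $v=G(Lv)$. Each $G(a,\cdot)$ is a supersolution.
The first lemma collects some routine facts.

\begin{lemma}\label{lem:basic}\
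\begin{enumerate}
\item For all functions $v,\psi$ on $W$,
\[
  \E(\psi v)=\langle\psi^2v,Lv\rangle+\sum_{xy}B_{xy}v_xv_y(\psi_x-\psi_y)^2.
\]
\item Every supersolution $v$ satisfies $v_a\geq v_yG_{ay}/G_{yy}$ for all $a,y\in W$.
\item Given $f$ and $R\subset W$, let $\chi$ minimize $\E$ subject to $\chi\geq\abs{f}$ on $R$. Then $\chi$ is zero or a supersolution.
Moreover, $\E(\chi)\leq\E(F)$ whenever $\abs{F}\geq\abs{f}$ on~$R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part is checked by expanding both sides. For the second, the function $v-v_yG(y,\cdot)/G_{yy}$ vanishes at $y$, and its image
under $L$ is nonnegative on $W\setminus\{y\}$. Hence the function is nonnegative. For the third, increasing a coordinate of $\chi$ is always allowed,
so $L\chi\geq0$. Finally, $\E(\abs{F})\leq\E(F)$.
\end{proof}

The next lemma is the key to all three theorems. It limits how fast a supersolution can vary relative to~$h$.

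\begin{lemma}\label{lem:tripod}
Let $\chi$ be a supersolution. For adjacent $x,y$ put $j_{xy}=\log(\chi_x/h_x)-\log(\chi_y/h_y)$, and let
\[
  T_y\eqdef\frac12\sum_{x\,:\,j_{xy}>0}B_{xy}\chi_x\chi_y\bigl(1-e^{-j_{xy}/2}\bigr)^2 .
\]
Then
\[
  T_y\leq\frac{\chi_y^2}{G_{yy}}\quad\text{for every }y,\qquad\text{and}\qquad\sum_yr_y^2T_y\leq\norm{\chi}^2 .
\]
\end{lemma}
\begin{proof}
Fix a vertex $a$. Put $w=G(a,\cdot)$ and $v=\sqrt{\chi w}$, and let
\[
  H_y^a\eqdef\frac12\sum_xB_{xy}\Bigl(\sqrt{\chi_x/\chi_y}-\sqrt{w_x/w_y}\Bigr)^2 .
\]
Since $\chi$ and $w$ are supersolutions, $L_{yy}\geq\frac12\sum_xB_{xy}(\chi_x/\chi_y+w_x/w_y)$. It follows that $(Lv)_y\geq v_yH_y^a$.
In particular $v$ is a supersolution. Applying $G$, we get for every vertex $b$
\begin{equation}\label{eq:hardy}
  \sum_yG_{by}v_yH_y^a\leq v_b .
\end{equation}
Keeping only the term $y=b$ shows that
\begin{equation}\label{eq:point}
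  H_y^a\leq1/G_{yy}\qquad\text{for all }a,y.
\end{equation}
By Lemma~\ref{lem:basic} we have $v_yG_{by}/G_{yy}\leq v_b$ and $\chi_yG_{ay}/G_{yy}\leq\chi_a$. Multiply the $y$-th term
of \eqref{eq:hardy} by the left sides of these two inequalities, and the right side of \eqref{eq:hardy} by their right sides.
As $v_y^2=\chi_yG_{ay}$, the result is
\[
  \sum_y\frac{\chi_y^2\,G_{ay}^2\,G_{by}^2}{G_{yy}^2}\,H_y^a\leq\chi_a\,G_{ab}\,\chi_b .
\]
Now sum over $a$ and $b$. Let $H_y$ be the mean of $H_y^a$ when $a$ is chosen with probability $G_{ay}^2/h_y^2$. We obtain
\begin{equation}\label{eq:sum}
  \sum_yr_y^2\chi_y^2H_y\leq\langle\chi,G\chi\rangle\leq\norm{\chi}^2 .
\end{equation}

By \eqref{eq:point} and \eqref{eq:sum}, it remains to check that $T_y\leq\chi_y^2H_y$. For $a$ chosen as above, the mean of $(G_{ax}/G_{ay})^2$
is $(h_x/h_y)^2$. So the mean of $\sqrt{G_{ax}/G_{ay}}$ is at most $\sqrt{h_x/h_y}$. If $j_{xy}>0$, then by Jensen's inequality
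the mean of $\bigl(\sqrt{\chi_x/\chi_y}-\sqrt{G_{ax}/G_{ay}}\bigr)^2$ is at least
\[
  \Bigl(\sqrt{\chi_x/\chi_y}-\sqrt{h_x/h_y}\Bigr)^2=\frac{\chi_x}{\chi_y}\bigl(1-e^{-j_{xy}/2}\bigr)^2 .
\]
Multiplying by $\frac12B_{xy}\chi_y^2$ and summing over such $x$ finishes the proof.
\end{proof}

The first bound in Lemma~\ref{lem:tripod} is useful where $r_y$ is small, and the second where $r_y$ is large.
Balancing them gives the energy bound promised in the sketch.

\begin{lemma}\label{lem:energy}
There is an absolute constant $C_0$ such that the following holds. Suppose that the degrees in $W$ are at most $\Delta$, where $\Delta\geq2$,
and that $h_x^2\geq z>0$ on a set $R\subset W$. Let $\phi$ and $\chi$ be supersolutions, and put $t=\log(h/\phi)$.
If $\norm{f}\leq1$ and $\abs{f}\leq\chi$ on $R$, then
\[
  \sum_{xy\subset R}B_{xy}\abs{f_xf_y}(t_x-t_y)^2\leq2\E(\chi)+C_0z^{-2/3}(\log\Delta)^2\,\E(\chi)^{2/3}.
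\]
\end{lemma}
\begin{proof}
Let $j_{xy}$ and $T_y$ be as in Lemma~\ref{lem:tripod}, and put $q_{xy}=(\chi_x/\phi_x)/(\chi_y/\phi_y)$. Then $t_x-t_y=\log q_{xy}-j_{xy}$, so
$(t_x-t_y)^2\leq2\log^2q_{xy}+2j_{xy}^2$. The first part of Lemma~\ref{lem:basic}, with $v=\phi$ and $\psi=\chi/\phi$, gives
\[
  \E(\chi)\geq\sum_{xy}B_{xy}\chi_x\chi_y\bigl(q_{xy}^{1/2}-q_{xy}^{-1/2}\bigr)^2\geq\sum_{xy}B_{xy}\chi_x\chi_y\log^2q_{xy}.
\]
This accounts for the term $2\E(\chi)$.

We turn to the contribution of $j_{xy}$. Name the ends of each edge inside $R$ so that $j_{xy}\geq0$, and give the edge the weight
$\omega_{xy}=B_{xy}\abs{f_xf_y}(1-e^{-j_{xy}/2})^2$. For an integer $i\geq0$, let $\Sigma_i$ be the total weight of the edges with $j_{xy}\geq i\log\Delta$.
We claim that, for every $r>0$,
\begin{equation}\label{eq:balance}
  \Sigma_i\leq\frac{2\norm{\chi}^2}{r^2}+\frac{2^{1-i}r\norm{\chi}}{z}.
\end{equation}
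By Lemma~\ref{lem:tripod}, the edges with $r_y\geq r$ have total weight at most $2\norm{\chi}^2/r^2$. If $r_y<r$, the same lemma gives
$T_y\leq r\chi_y^2/h_y^2$. Hence, for such $y$,
\[
  \sum_x\omega_{xy}\leq2\frac{\abs{f_y}}{\chi_y}T_y\leq\frac{2r}{z}\abs{f_y}\chi_y .
\]
Summing over $y$ and using Cauchy--Schwarz proves \eqref{eq:balance} for $i=0$. For $i\geq1$ we charge each edge to its other end.
If $r_y<r$ and $j_{xy}\geq i\log\Delta$, then
\[
  \omega_{xy}\leq2\frac{\abs{f_x}}{\chi_x}T_y\leq2r\frac{\abs{f_x}}{\chi_x}\cdot e^{-2j_{xy}}\frac{\chi_x^2}{h_x^2}
  \leq\frac{2r}{z}\Delta^{-2i}\abs{f_x}\chi_x .
\]
Each $x$ is charged at most $\Delta$ times, and $\Delta^{1-2i}\leq2^{-i}$. This proves \eqref{eq:balance}.

Taking $r^3=2^iz\norm{\chi}$ in \eqref{eq:balance} yields $\Sigma_i\leq4\cdot2^{-2i/3}z^{-2/3}\norm{\chi}^{4/3}$.
For $j\geq0$ we have $j\leq(2+j)(1-e^{-j/2})$, and $2+j\leq(i+4)\log\Delta$ when $j<(i+1)\log\Delta$. Therefore
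\[
  \sum_{xy\subset R}B_{xy}\abs{f_xf_y}j_{xy}^2\leq(\log\Delta)^2\sum_{i\geq0}(i+4)^2\Sigma_i .
\]
Since $\norm{\chi}^2\leq\E(\chi)$, the lemma holds with $C_0=8\sum_{i\geq0}(i+4)^22^{-2i/3}$.
\end{proof}

We use these lemmas to prove the following local version of Theorem~\ref{thm:mult}. It assumes neither connectivity nor
a bound on the number of negative eigenvalues.

\begin{proposition}\label{prop:local}
Let $M$ be a symmetric $n\times n$ matrix whose off-diagonal entries are nonpositive, with at most $\Delta$ of them nonzero in each row,
where $\Delta\geq2$. Let $s>1$, and suppose that $M_U$ is positive definite whenever $\abs{U}\leq s$. Then
$\dim\ker M\leq C_1n(\log\Delta/\log s)^3$ for an absolute constant~$C_1$.
\end{proposition}

Until the proposition is proved, $M$ is such a matrix, and adjacency refers to the graph of its nonzero off-diagonal entries. Set
\[
  K=\sqrt{2^{13}(C_0+5)},\qquad \Lambda=\frac{\log s}{25},\qquad z=\left(\frac{K\log\Delta}{\Lambda}\right)^3 .
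\]
We will show that $\dim\ker M\leq5zn$, and so we may assume that $z<1$. We also put
\[
  \ell=\log(2\Delta)+\tfrac32\log(1/z),\qquad s_0=4e^{8\Lambda}/z .
\]
From $\log(1/z)\leq6z^{-1/6}$ we get $\ell\leq15z^{-1/6}\log\Delta$. As $K\geq60$, this implies
\begin{equation}\label{eq:ell}
  \Lambda\geq4z^{-1/6}\ell\geq4\ell .
\end{equation}
In particular $e^\Lambda\geq20(\Delta+1)/z^2$, and $1\leq s_0\leq s$. For $\abs{U}\leq s$, write $G_U=(M_U+I)^{-1}$.

The first step is the rescaling. It is similar in spirit to Forster's normalization of a set of vectors \cite{forster}.

\begin{lemma}\label{lem:scale}
After replacing $M$ by $D^{-1/2}MD^{-1/2}$ for a suitable positive diagonal matrix $D$, every vertex $x$ satisfies
\begin{equation}\label{eq:scale}
  \max\bigl\{\norm{G_U(x,\cdot)}^2:x\in U,\ \abs{U}\leq s_0\bigr\}=z .
\end{equation}
\end{lemma}
\begin{proof}
After the replacement, the left side of \eqref{eq:scale} is
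\[
  Z_x(D)=\max_U\sum_{y\in U}D_xD_y\bigl((M_U+D_U)^{-1}\bigr)_{xy}^2 .
\]
Since each $M_U$ is positive definite, this expression is continuous in $D\in[0,\infty)^n$. It vanishes when $D_x=0$.
The choice $U=\{x\}$ shows that $Z_x(D)\geq D_x^2/(M_{xx}+D_x)^2$, which exceeds $z$ when $D_x=b$ and $b$ is large.
So each $Z_x-z$ is negative on the face $D_x=0$ of the cube $[0,b]^n$ and positive on the opposite face.
By the Poincar\'e--Miranda theorem \cite{kulpa}, these functions have a common zero. All its coordinates are positive.
\end{proof}

The replacement affects neither the hypotheses nor the nullity, so we assume \eqref{eq:scale} from now on.
For each $x$, fix a set $U_x$ that attains the maximum. Passing to the component of $x$, we may take $U_x$ to be connected.

Next, given a vertex $o$, we build the set on which we shall work, together with a function $t$ that measures the depth from~$o$.

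\begin{lemma}\label{lem:domain}
For every vertex $o$ there are a connected set $W$ with $\abs{W}\leq s$, a subset $Y\subset W$ containing $o$, and a supersolution $\phi$ of $L=M_W+I$
with the following properties. Put $t=\log(h/\phi)$ on $Y$, and $t=+\infty$ on $W\setminus Y$. Then
\begin{enumerate}
\item $h_x^2\geq z$ for all $x\in Y$, and $t_o\leq\ell$;
\item if $t_x\leq8\Lambda$, then every neighbor $y$ of $x$ in the graph of $M$ lies in $Y$ and satisfies $\abs{t_x-t_y}\leq\ell$;
\item at most $s_0$ vertices satisfy $t_x\leq4\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be the $0/1$ adjacency matrix of the graph of $M$. For a set $W\ni o$ with $\abs{W}\leq s$, define
\[
  \phi^W=\bigl(M_W+I-\tfrac{1}{2\Delta}A_W\bigr)^{-1}\delta_o .
\]
The matrix being inverted has nonpositive off-diagonal entries and is at least $\frac12I$. Hence $\phi^W$ is nonnegative, it increases with $W$,
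and $\norm{\phi^W}\leq2$. Let $S(W)$ consist of $o$ and of the vertices at which $\phi^W\geq\sqrt z\,e^{-8\Lambda}$. Let $Y(W)$ consist of $S(W)$
and its neighbors, and let $W'=\bigcup_{x\in Y(W)}U_x$. Then $\abs{S(W)}\leq5e^{16\Lambda}/z$, and so
\[
  \abs{W'}\leq(\Delta+1)\cdot5e^{16\Lambda}z^{-1}\cdot s_0\leq e^{25\Lambda}=s .
\]
The map $W\mapsto W'$ is monotone. Iterating it from $\{o\}$, we obtain an increasing sequence of connected sets, which stabilizes at a set with $W'=W$.
Take this $W$, together with $Y=Y(W)$ and $\phi=\phi^W$.

For $x\in Y$ we have $U_x\subset W$, and so $h_x^2\geq z$ by \eqref{eq:scale}. Since $L\phi=\delta_o+\frac1{2\Delta}A_W\phi$, the function $\phi$ is a supersolution.
Applying $G$ to this equation and using \eqref{eq:hG}, we find that $\phi_o\geq G_{oo}\geq z$, and that
\[
  \phi_y\geq\frac{G_{yy}\phi_x}{2\Delta}\geq\frac{z\phi_x}{2\Delta}\qquad\text{for adjacent }x,y\in Y.
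\]
As $\sqrt z\leq h\leq1$ on $Y$, it follows that $t_o\leq\ell$ and that $\abs{t_x-t_y}\leq\ell$ for adjacent $x,y\in Y$.
If $t_x\leq8\Lambda$, then $\phi_x\geq\sqrt z\,e^{-8\Lambda}$, so $x\in S(W)$ and the neighbors of $x$ are in $Y$.
If $t_x\leq4\Lambda$, then $\phi_x^2\geq ze^{-8\Lambda}$, and $\norm{\phi}\leq2$ allows at most $s_0$ such vertices.
\end{proof}

Keep the notation of Lemma~\ref{lem:domain}. We now show that solutions can be cut off cheaply. The argument is a Caccioppoli-type
iteration, and it closes because the exponent $2/3$ in Lemma~\ref{lem:energy} is less than~$1$.

\begin{lemma}\label{lem:cutoff}
Let $v$ be a function on $W$ such that $(Lv)_x\in\{0,v_x\}$ whenever $\Lambda\leq t_x\leq8\Lambda$. Let $\psi=\eta(t)$, where
$\eta$ is $(1/\Lambda)$-Lipschitz and is constant on each of $(-\infty,3\Lambda]$ and $[6\Lambda,+\infty]$. Then
\[
  \sum_{xy}B_{xy}\abs{v_xv_y}(\psi_x-\psi_y)^2\leq\tfrac14\norm{v}^2 .
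\]
\end{lemma}
\begin{proof}
We may assume that $\norm{v}=1$. For $i\geq0$ put
\begin{align*}
  R_i&=\{x:\Lambda+2^{-i}\Lambda\leq t_x\leq8\Lambda-2^{-i}\Lambda\},\\
  X_i&=\min\{\E(\chi):\chi\geq\abs{v}\text{ on }R_i\},\\
  E_i&=\sum_{xy\subset R_i}B_{xy}\abs{v_xv_y}(t_x-t_y)^2 .
\end{align*}
Since $G_{xx}\geq z$ on $Y$, the function $z^{-1}G\abs{v}$ is at least $\abs{v}$ on $Y$. Its energy is at most $z^{-2}$. Thus $X_i\leq z^{-2}$, and so
$X_i\leq z^{-2/3}X_i^{2/3}$. By Lemma~\ref{lem:basic}, the minimizer that defines $X_i$ is a supersolution, unless it is zero, in which case $E_i=0$.
So Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:EX}
  E_i\leq(C_0+5)z^{-2/3}(\log\Delta)^2X_i^{2/3}=2^{-13}\Lambda^2X_i^{2/3}.
\end{equation}

Let $i_0$ be the least integer with $2^{i_0}\geq z^{-1/6}$, and let $0\leq i<i_0$. By \eqref{eq:ell} we have $\ell\leq2^{-i-2}\Lambda$.
Let $\zeta$ be the function of $t$ that equals $1$ on the interval defining $R_i$ and decreases linearly to $0$ over a distance $2^{-i-2}\Lambda$ on either side.
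Every edge along which $\zeta$ changes has both ends in $R_{i+1}$, by the second property in Lemma~\ref{lem:domain}.
Also $\langle\zeta^2v,Lv\rangle\leq1$. Hence Lemma~\ref{lem:basic} and \eqref{eq:EX} give
\[
  X_i\leq\E(\zeta v)\leq1+\bigl(2^{i+2}/\Lambda\bigr)^2E_{i+1}\leq1+2^{2i-9}X_{i+1}^{2/3}.
\]
We deduce that $X_i\leq2^{12i+1}$ for all $i\leq i_0$, by downward induction. Indeed, $X_{i_0}\leq z^{-2}\leq2^{12i_0}$, and
the bound for $i+1$ implies $X_i\leq1+2^{10i}$.

In particular $X_0\leq2$, and so $E_0\leq\Lambda^2/4$ by \eqref{eq:EX}. Since $\ell\leq\Lambda$, every edge along which $\psi$ changes lies inside $R_0$.
The sum in the lemma is therefore at most $E_0/\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $f\in\ker M$, fix a vertex $o$, and apply Lemma~\ref{lem:domain}. We restrict $f$ to $W$, which does not increase its norm.
Then $(Lf)_x=f_x$ whenever $t_x\leq8\Lambda$, because all neighbors of such a vertex lie in~$W$.

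Put $U=\{x:t_x\leq4\Lambda\}$. Let $u=G(o,\cdot)$, and let $u'$ be $G_U(o,\cdot)$ extended by zero. As $o\in U$ and $\abs{U}\leq s_0$, we have
$\norm{u'}^2\leq z$ by \eqref{eq:scale}. The function $L(u-u')$ vanishes on $U$, so $u'$ is the $\E$-orthogonal projection of $u$ to the functions
supported on~$U$.

Let $\psi$ equal $1$ for $t\leq3\Lambda$, equal $0$ for $t\geq4\Lambda$, and be linear in $t$ in between. Then $\psi u$ is supported on $U$.
Since $Lu=\delta_o$ and $t_o<\Lambda$, Lemmas~\ref{lem:basic} and~\ref{lem:cutoff} give
\[
  \E(u-u')\leq\E\bigl((1-\psi)u\bigr)=\sum_{xy}B_{xy}u_xu_y(\psi_x-\psi_y)^2\leq\tfrac14\norm{u}^2 .
\]
Thus $\norm{u-u'}\leq\frac12\norm{u}$, which implies $\norm{u}\leq2\norm{u'}\leq2\sqrt z$. Consequently $\E(u-u')\leq z$.

Similarly, let $\psi'$ equal $1$ for $t\leq5\Lambda$, equal $0$ for $t\geq6\Lambda$, and be linear in between. Put $F=\psi'f$.
The same two lemmas give $\E(F)\leq\frac54\norm{f}^2$. As $\psi'=1$ on $U$ and on its neighbors, $LF=f$ on~$U$. Therefore
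\[
  f_o=\langle u,LF\rangle=\langle u',f\rangle+\langle u-u',LF\rangle .
\]
By Cauchy--Schwarz, applied to the second term with the form $\E$, we get $\abs{f_o}\leq(1+\sqrt{5/4})\sqrt z\,\norm{f}$.
So $f_o^2\leq5z\norm{f}^2$ for every $f\in\ker M$. This says that the $o$-th diagonal entry of the orthogonal projection onto $\ker M$ is at most $5z$.
Taking the trace, we conclude that $\dim\ker M\leq5zn$.
\end{proof}

It remains to reduce Theorem~\ref{thm:mult} to the proposition. We may assume that $\Delta\leq n^{1/10}$, since otherwise the bound is trivial for $C\geq1000$.
Put $s=\sqrt n$. If some set $U_0$ of at most $s+1$ vertices is such that $M_{U_0}$ has a negative eigenvalue, fix one, and let $X$ be the set of vertices within distance $2$
of it. Otherwise let $X$ be empty. In both cases $\abs{X}\leq(s+1)(\Delta^2+1)\leq4n^{7/10}$.

We claim that $M_U$ is positive definite for every set $U$ that is disjoint from $X$ and has at most $s$ vertices. If not, there is a connected counterexample $U$.
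As $\Gamma$ is connected, we can add a neighbor to $U$, obtaining a set $U_1$. By the Perron--Frobenius theorem the least eigenvalue strictly decreases, so
$M_{U_1}$ has a negative eigenvalue. Hence $U_0$ exists, and $U_1$ is at distance at least $2$ from it. Then $M_{U_0\cup U_1}$ has two negative eigenvalues,
which contradicts interlacing.

So Proposition~\ref{prop:local} applies to the submatrix obtained by deleting $X$. The deletion decreases the nullity by at most $\abs{X}$. Thus
\[
  \dim\ker M\leq8C_1n\left(\frac{\log\Delta}{\log n}\right)^3+4n^{7/10},
\]
and Theorem~\ref{thm:mult} follows.

\section{Proofs of Theorems~\protect\ref{thm:lines} and~\protect\ref{thm:walk}}\label{sec:apps}
\paragraph{Equiangular lines}
We need to choose the signs of the vectors so that the graph has small degrees. The following lemma comes from Balla's projection method \cite{balla,bb}.
We include its short proof.

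\begin{lemma}\label{lem:switch}
Any equiangular lines with angle $\arccos\alpha$ are spanned by unit vectors whose graph has maximum degree at most $6\alpha^{-4}$.
\end{lemma}
\begin{proof}
Let $v_1,\dotsc,v_N$ be unit vectors along the lines. Given unit vectors $x$ and $y$, put $b_i=\langle v_i,x\rangle\langle v_i,y\rangle$. Let $\bar b$ be the mean of the $b_i$,
and let $c_i=b_i-\bar b$. Since $\sum c_i=0$, we have $\norm{\sum c_iv_i\otimes v_i}^2=(1-\alpha^2)\norm{c}^2$. Hence
$\norm{c}^2=\langle\sum c_iv_i\otimes v_i,x\otimes y\rangle\leq\norm{c}$, that is,
\begin{equation}\label{eq:var}
  \sum_i(b_i-\bar b)^2\leq1 .
\end{equation}
Let $w$ be a unit eigenvector of $\sum v_iv_i^T$ for its largest eigenvalue $\theta$. Comparing the traces of the Gram matrix and of its square gives $\theta\geq\alpha^2N$.
Choose the signs of the $v_i$ so that $w_i\eqdef\langle v_i,w\rangle\geq0$.

With $x=y=w$ we have $\bar b=\theta/N\geq\alpha^2$. By \eqref{eq:var}, at most $4\alpha^{-4}$ indices have $w_i^2<\alpha^2/2$.
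With $x=w$ and $y=v_j$ we have $\bar b=\theta w_j/N\geq0$, while $b_i=-\alpha w_i$ for each neighbor $i$ of $j$.
By \eqref{eq:var}, at most $2\alpha^{-4}$ neighbors of $j$ have $w_i^2\geq\alpha^2/2$.
\end{proof}

The rest of the deduction follows \cite{jtyzz}. Take $N=N_\alpha(d)\geq d$ lines, and let $A$ be the adjacency matrix of the graph from Lemma~\ref{lem:switch}.
By \eqref{eq:gram}, the matrix $Q=\lambda I-A+\frac12J$ is positive semidefinite of rank at most~$d$. Let $m$ be the nullity of $\lambda I-A$.

Suppose first that $\lambda I-A$ is positive semidefinite. If $m=0$, then $N\leq d$. Otherwise $m$ is the number of components of spectral radius $\lambda$,
so $k<\infty$ and $m\leq N/k$. The kernel of $Q$ consists of the vectors in the kernel of $\lambda I-A$ whose coordinates sum to zero, so it has dimension $m-1$.
Hence $N\leq d+m-1$, and therefore $N\leq k(d-1)/(k-1)$.

Suppose next that some component has spectral radius greater than $\lambda$. The form $\lambda I-A$ is nonnegative on the vectors whose coordinates sum to zero, so it has
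only one negative eigenvalue. Moreover, every other component has spectral radius less than $\lambda$. Otherwise, a combination of the two Perron vectors with zero sum
would make the form negative. So $m$ is the nullity of $\lambda I-A$ on a single component.

Put $\delta=(\log(2/\alpha)/\log d)^3$. If that component has at most $\sqrt N$ vertices, then $m\leq\sqrt N=O(\delta N)$. If it has more, then
Theorem~\ref{thm:mult} with $\Delta=(2/\alpha)^4$ again gives $m=O(\delta N)$. As $N\leq d+1+m$ and $1=O(\delta d)$, we obtain $N\leq d+C'\delta N$
for an absolute constant~$C'$. If $C$ is large and $d\geq(2/\alpha)^C$, then $C'\delta\leq1/2$, and so $N\leq d+2C'\delta d$. This proves the second part of
Theorem~\ref{thm:lines}.

If $d\geq(2/\alpha)^{Ck^{1/3}}$ with $C$ large, then $\delta\leq1/(C^3k)$ and $d\geq6k$. Hence
\[
  d+C\delta d\leq d+\frac{d}{2k}\leq d+\frac dk-3\leq\left\lfloor\frac{k(d-1)}{k-1}\right\rfloor .
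\]
The matching lower bound $N_\alpha(d)\geq\lfloor k(d-1)/(k-1)\rfloor$ holds for every $d$ \cite[Proposition~3.2]{jtyzz}.
This proves the first part.

\paragraph{Return probabilities}
Let the graph in Theorem~\ref{thm:walk} have degree $\Delta$, and let $P$ be its transition operator on $\ell^2$, so that $\norm{P}=\rho$. For $0<\veps\leq1-\rho$, put
\[
  L=\frac{(\rho+\veps)I-P}{\veps}\succeq I,\qquad G=L^{-1}=\veps\sum_{i\geq0}\frac{P^i}{(\rho+\veps)^{i+1}} .
\]
Lemma~\ref{lem:tripod} remains true for this infinite matrix and for $\chi=G(o,\cdot)\in\ell^2$. Indeed, its proof manipulates only sums of nonnegative terms.
Besides $G\preceq I$, it uses only that a positive $v$ with $Lv\geq0$ satisfies $v\geq G(Lv)$ and $v_a\geq v_yG_{ay}/G_{yy}$.
Both inequalities follow from the finite case by exhausting the graph with finite connected sets, whose Green functions increase to~$G$.

By transitivity, $h_y=h$, $r_y=r$ and $G_{yy}=G_{oo}$ do not depend on~$y$. From $L\chi\geq0$ we get $\chi_y\geq\chi_x/\Delta$ for adjacent $x$ and $y$.
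So, when $\chi_x>\chi_y$,
\[
  \chi_x\chi_y\Bigl(1-\sqrt{\chi_y/\chi_x}\Bigr)^2\geq\frac{\chi_y}{4\chi_x}(\chi_x-\chi_y)^2\geq\frac{(\chi_x-\chi_y)^2}{4\Delta}.
\]
Since $B_{xy}=1/(\veps\Delta)$, it follows that
\[
  \sum_yT_y\geq\frac{\langle\chi,(I-P)\chi\rangle}{8\Delta\veps}\geq\frac{c}{\veps}\norm{\chi}^2,\qquad\text{where }c=\frac{1-\rho}{8\Delta}.
\]
The two bounds of Lemma~\ref{lem:tripod} now give $G_{oo}\leq\veps/c$ and $r^2\leq\veps/c$. Hence
\[
  \veps^2\sum_{i\geq0}\frac{(i+1)p_i}{(\rho+\veps)^{i+2}}=h^2=rG_{oo}\leq(\veps/c)^{3/2}.
\]
For large $n$, take $\veps=\rho/n$ and keep only the terms with even $i<2n$. By the spectral theorem, $p_{2i}\rho^{-2i}$ is nonincreasing in~$i$,
so the left side is at least $e^{-2}p_{2n}\rho^{-2n}$. Thus $p_{2n}=O(\rho^{2n}n^{-3/2})$. The spectral theorem also gives $p_{2n+1}\leq\rho\,p_{2n}$,
and Theorem~\ref{thm:walk} follows.

\section{Open problems}\label{sec:open}
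\begin{itemize}
\item Is the multiplicity of the second eigenvalue always $o(n/\log^3n)$ for connected graphs of bounded degree? Theorem~\ref{thm:walk} is sharp,
so Lemma~\ref{lem:tripod} has no room to spare in the exponent. The comparison with generalized polygons suggests that a proof would need
an arithmetic ingredient.

\item For $\alpha=1/(2k-1)$, what is the least $d_0$ such that $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$ for all $d\geq d_0$?
Theorem~\ref{thm:lines} gives $\log d_0=O(k^{1/3}\log k)$. I do not know whether $\log d_0$ grows like a power of~$k$.

\item The constant in Theorem~\ref{thm:lines} is too large to be informative when $d$ is a small power of $1/\alpha$.
By \eqref{eq:gram}, the incidence graph of a generalized hexagon of order $q$ gives $(\frac{12}{11}+o(1))d$ equiangular lines with $\lambda=\sqrt{3q}$ and
$d=\Theta(\alpha^{-10})$. Is this asymptotically optimal as $q\to\infty$?
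\end{itemize}

\end{document}
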